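\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\x}{\times}
\newcommand{\til}{\widetilde}
\newcommand{\bbar}{\overline}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}

\title[Marked lens rigidity and unique continuation]{Marked lens rigidity and unique continuation in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a compact manifold of dimension $n\geq 3$, consider two negatively curved metrics with strictly convex boundary, one smooth and the other real analytic in the interior. We show that they are isometric if they have the same marked lens data. There is no assumption on the topology, the trapped set, the pinching, or the distance between the metrics. On a closed manifold, it is enough to know the marked lengths of the geodesics with endpoints in an arbitrarily small open set. Both results come from a unique continuation theorem for the transport equation which requires no convexity.
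\end{abstract}

\maketitle

\section{Introduction}

The lens rigidity problem asks whether a Riemannian metric is determined by the endpoints, the directions and the lengths of the geodesics that cross the manifold. Guillarmou \cite{Gu} began its systematic study in the presence of a hyperbolic trapped set, the main examples being negatively curved manifolds with strictly convex boundary. In dimension $n\geq 3$, the known approaches for this class are perturbative, or else continue an isometry inwards from the boundary. Unless both metrics are analytic, this continuation uses strictly convex hypersurfaces, so it stops at the convex core. In this paper we continue the isometry through the convex core when one of the two metrics is only smooth.

\subsection{Negative curvature}
Let $M$ be a compact connected manifold with boundary, and $g$ a smooth metric of negative sectional curvature for which $\pl M$ is strictly convex. We denote by $\til M$ the universal cover and by $d_g$ the distance of the lifted metric. The restriction of $d_g$ to $\pl\til M\x\pl\til M$ is the \emph{marked boundary distance}. It records the length of the geodesic joining two boundary points in each homotopy class. Two metrics have the same marked boundary distance exactly when they have the same \emph{marked lens data}, that is, the same lens data with corresponding geodesics homotopic with fixed endpoints \cite{GuMa}. It is conjectured that these data determine the metric \cite[Conjecture 1.6]{CGL}. We prove this when one of the metrics is analytic.

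\begin{theo}\label{Th1}
Let $M$ be a compact connected manifold with boundary, of dimension $n\geq 3$. Let $g,g'$ be smooth metrics of negative sectional curvature with strictly convex boundary, and assume that $g'$ is real analytic in the interior of $M$. If $d_g=d_{g'}$ on $\pl\til M\x\pl\til M$, then there is a diffeomorphism $\phi:M\to M$ with $\phi^*g'=g$ and $\phi|_{\pl M}={\rm Id}$.
\end{theo}

Thus a dense set of negatively curved metrics is globally rigid among all smooth negatively curved metrics. This set contains the convex co-compact locally symmetric metrics of rank one, whatever their convex core, and the negatively curved Einstein metrics, which are analytic by \cite{DeKa}.

The same method applies to closed manifolds, with data on any open set.

\begin{theo}\label{Th2}
Let $g,g'$ be smooth metrics of negative sectional curvature on a closed connected manifold $M$ of dimension $n\geq 3$, with $g'$ real analytic. Let $U\subset M$ be a non-empty open set and $\til U$ its preimage in $\til M$. If $d_g=d_{g'}$ on $\til U\x\til U$, then there is a diffeomorphism $\phi:M\to M$, homotopic to the identity, with $\phi^*g'=g$ and $\phi|_U={\rm Id}$.
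\end{theo}

The closest earlier results are the following.\\
1) Guillarmou \cite{Gu} proved deformation lens rigidity in all dimensions. Local rigidity, for metrics close in a $C^N$ norm, is due to Lefeuvre \cite{Le} for marked data and to Ceki\'c--Guillarmou--Lefeuvre \cite{CGL} for unmarked data.\\
2) Marked rigidity holds for surfaces, by Guillarmou--Mazzucchelli \cite{GuMa} and Erchenko--Lefeuvre \cite{ErLe}. For non-trapping surfaces, see the recent work of Stefanov \cite{St}.\\
3) For $n\geq3$, Stefanov--Uhlmann--Vasy \cite{SUV} recover a smooth metric in a region foliated by strictly convex hypersurfaces. In negative curvature this gives the complement of the convex core, and the whole manifold if it is simply connected. For the linear problem near a strictly convex boundary point, see also \cite{TT}.\\
4) Guedes Bonthonneau--Guillarmou--J\'ez\'equel \cite{BGJ} prove rigidity from unmarked scattering data when \emph{both} metrics are analytic. There, an isometry near the boundary extends by analytic continuation. In Theorem \ref{Th1} the analyticity of $g$ is part of the conclusion.\\
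5) On closed manifolds, the Burns--Katok conjecture \cite{BuKa} on the marked length spectrum holds for surfaces \cite{Ot,Cr}, when one metric is locally symmetric \cite{Ha}, and for nearby metrics \cite{GuLe}.

If the convex core has totally geodesic boundary, as in the example singled out in \cite{CGL}, the geodesics tangent to that boundary are all trapped. In Theorem \ref{Th2} with $U$ a small ball, the unknown region is strictly concave. In neither case do the data contain short geodesics that enter the unknown region.

\subsection{More general results}
Theorems \ref{Th1} and \ref{Th2} follow from a single statement. We say that a complete connected manifold without boundary is \emph{admissible} if its sectional curvature lies in an interval $[-b^2,-a^2]$ with $a>0$, and each covariant derivative of its curvature tensor is bounded.

\begin{theo}\label{Th3}
Let $(M,g)$ and $(M',g')$ be admissible manifolds of dimension $n\geq3$, whose fundamental groups are identified with a group $\Gamma$. Let $U\subset M$ and $U'\subset M'$ be non-empty open sets with compact complements. Let $\iota:\til U\to\til U'$ be a $\Gamma$-equivariant bijection such that $d_{g'}(\iota p,\iota q)=d_g(p,q)$ for all $p,q\in\til U$. If $g'$ is real analytic near $M'\setminus U'$, then $\iota$ extends to an equivariant isometry $\til M\to\til M'$.
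\end{theo}

Let $\pi:SM\to M$ be the unit tangent bundle, $\varphi_t$ the geodesic flow and $X$ its generator. The data in Theorem \ref{Th3} produce a smooth conjugacy between the geodesic flows, which maps fibers to fibers over $U$. The main point is that this last property propagates.

\begin{theo}\label{Th4}
Let $(M,g)$ be a smooth connected manifold without boundary, of dimension $n\geq3$. Let $\Sigma\subsetneq M$ be a compact set on which the sectional curvature is negative. Let $y:SM\to N$ be a smooth map to a Riemannian manifold of any dimension, such that every curve $t\mapsto y(\varphi_t(z))$ is a geodesic. Assume that the metric of $N$ is real analytic near $y(\pi^{-1}(\Sigma))$. If $y$ is constant on $S_xM$ for all $x\notin\Sigma$, then $y$ is constant on $S_xM$ for all $x\in M$.
\end{theo}

\subsection{Unique continuation for the transport equation}
The proof of Theorem \ref{Th4} has two steps. We first show that $y$ is analytic along the fibers of $SM$, although $g$ is only smooth. It therefore extends holomorphically, in the fibers, to a bundle
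\[Z_R=\{(x,v);\ v\in T_xM\otimes\cc,\ g(v,v)=1,\ |{\rm Im}\,v|^2<R\},\]
where $g$ is extended by complex bilinearity. We then apply the following theorem, which needs no curvature assumption. Here $w_k$ is the component of degree $k$ of $w$ in vertical spherical harmonics, and analyticity in the fibers is defined in Section \ref{sec:fibers}.

\begin{theo}\label{Th5}
Let $(M,g)$ be a smooth connected manifold without boundary, of dimension $n\geq3$. Let $w=(w^1,\dots,w^L)$ be analytic in the fibers and supported over a compact set $\Sigma\subsetneq M$. Assume that for each $j$ there are an integer $m_j\geq0$ and a smooth function $p^j$, polynomial of degree at most $m_j$ in $v$, such that
\[w^j_k=0\ \textrm{ for }k<m_j,\qquad |Xw^j-p^j|\leq C|w|\ \textrm{ on }Z_R\]
for some $C,R>0$. Then $w=0$.
\end{theo}

The polynomials $p^j$ are unknown and are not assumed to be small. In the application they contain the difference between the two connections. The proof is a Carleman estimate on $Z_R$, whose weight is an arbitrary function on $M$ without critical points on $\Sigma$. Holomorphy in $v$ supplies the positivity that usually comes from convexity. The terms $p^j$ are absorbed because, for $n\geq3$, every complex hyperplane through $0$ meets the real unit sphere.

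\subsection{Comments}
1) We do not prove the full conjectures of \cite{CGL}: we need one metric to be analytic, and we need the marking. Analyticity is used for Proposition \ref{analytic} and for the resulting extension of the geodesic equation to $Z_R$. The marking is used to construct the conjugacy. Likewise, Theorem \ref{Th2} uses more data than the marked length spectrum.

2) Several ingredients are borrowed. Lemma \ref{PS} is a version of the Carleman estimate of Paternain--Salo \cite{PaSa}, which we combine with the classical method of majorants. The construction of the conjugacy from Busemann functions is standard \cite{Ot,Ha}, and so is the strategy of proving its smoothness leaf by leaf \cite{LMM,Jo}. That partial analyticity can replace pseudoconvexity is known for wave equations from Tataru \cite{Ta} and Robbiano--Zuily \cite{RoZu}. For surfaces, complexified fibers appear in the transport twistor spaces of Bohr--Paternain \cite{BoPa}.

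\section{Geometric setting and dynamical properties}

\subsection{The fibers of $SM$ and their complexification}\label{sec:fibers}
Let $\Delta\geq0$ be the Laplacian in the fibers of $SM$. A function on $SM$ decomposes as
\[u=\sum_{k\geq0}u_k,\qquad \Delta u_k=\la_ku_k,\qquad \la_k=k(k+n-2).\]
We use the notation $u_{\leq m}$, $u_{>m}$, and so on, for partial sums. We say that $u$ has degree at most $m$ if $u_{>m}=0$; this means that $u$ is a polynomial of degree at most $m$ in $v$. Recall that $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$.

Let $FM$ be the orthonormal frame bundle. Let $H_1,\dots,H_n$ be its standard horizontal fields, and $V_\alpha$ the vertical fields generated by the rotations in the coordinate planes. Set
\[Q=\{v\in\cc^n;\ v\cdot v=1\},\qquad Q_R=\{v\in Q;\ |{\rm Im}\,v|^2<R\},\]
where $v\cdot v=\sum v_j^2$. We give $Q$ the volume induced by $\cc^n$, which is $O(n)$-invariant. Functions on $Z_R$ are the $O(n)$-invariant functions on $FM\x Q_R$. We write $\nabla u=(H_1u,\dots,H_nu)$ for the horizontal derivative, and define on $Z_R$ the complex vector fields
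\[X=\sum_jv_jH_j,\qquad \bbar X=\sum_j\bar v_jH_j.\]
The first one extends the geodesic vector field. Both have zero divergence and annihilate $|{\rm Im}\,v|^2$, so integration by parts produces no boundary term on $\pl Z_R$. The bracket $[X,\bbar X]=\sum v_i\bar v_j[H_i,H_j]$ is given by the curvature, and is tangent to the fibers of $Z_R$.

We say that a smooth function $u$ is \emph{analytic in the fibers} over a compact set if, over this set,
\begin{equation}\label{defan}
|u_k|+|\nabla u_k|\leq Ce^{-ck}\quad\textrm{for some }C,c>0\textrm{ and all }k.
\end{equation}
Each $v\in Q$ has the form $\cosh(r)e+i\sinh(r)e'$, with $r\geq0$ and $e,e'$ real and orthonormal. A polynomial of degree $k$ restricts to a trigonometric polynomial on the great circle through $e,e'$, so its modulus at $v$ is at most $e^{kr}$ times its supremum on the real sphere. Hence, under \eqref{defan} and for $R$ small, $\sum u_k$ converges in $C^1(\bbar{Z_R})$ to a function that is holomorphic in $v$. We still denote it by $u$.

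\subsection{The conjugacy}
In the rest of this section we make the assumptions of Theorem \ref{Th3}, except for analyticity. We set $\Sigma=M\setminus U$, which we may assume to be non-empty. The map $\iota$ preserves distances, so it is a Riemannian isometry between open sets. Since the complements of $U,U'$ are compact, $\til U$ and $\til U'$ are \emph{cobounded}: they meet every ball of some fixed radius.

\begin{lemm}\label{conj}
There is an equivariant, uniformly continuous homeomorphism $\Psi:S\til M\to S\til M'$ such that $\Psi\circ\varphi_t=\varphi'_t\circ\Psi$ and $\Psi=d\iota$ over $\til U$. It maps strong stable and strong unstable leaves to leaves of the same type.
\end{lemm}
\begin{proof}
An isometry between cobounded subsets of Gromov hyperbolic spaces extends to the ideal boundaries. We get an equivariant homeomorphism $\xi\mapsto\xi'$. Normalize the Busemann functions at a point $o\in\til U$ and at $\iota o$. Writing Busemann functions and Gromov products as limits along sequences in $\til U$, we find
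\begin{equation}\label{buse}
b'_{\xi'}\circ\iota=b_\xi\ \textrm{ on }\til U,\qquad (\xi'|\eta')_{\iota o}=(\xi|\eta)_o.
\end{equation}
A vector $z\in S\til M$ has Hopf coordinates $(z^-,z^+,b_{z^+}(\pi z))$, where $z^\pm$ are the endpoints of its geodesic. Define $\Psi$ in these coordinates by $(\eta,\xi,s)\mapsto(\eta',\xi',s)$. This is a homeomorphism conjugating the flows. It is equivariant because, by \eqref{buse}, the cocycles $b_{\gamma\xi}(\gamma o)$ agree for the two metrics.

The map $\Psi$ preserves strong stable leaves by definition. It preserves strong unstable leaves because $b_{z^-}(\pi z)+b_{z^+}(\pi z)=-2(z^-|z^+)_o$. At $\pi z$ one has $z=-\nabla b_{z^+}=\nabla b_{z^-}$, so differentiating \eqref{buse} shows that $\Psi=d\iota$ over $\til U$. Finally, $d\iota$ is a local isometry for the Sasaki metrics and $\Sigma$ is compact, which gives uniform continuity.
\end{proof}

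\subsection{Smoothness of the conjugacy}
We identify each strong unstable leaf with a horosphere, and give it the induced metric. We use the following standard facts on admissible manifolds; see \cite{HeIH}, \cite[Chapter 6]{KaHa} and \cite[Chapter 7]{PPS}. The leaves are uniformly smooth, and local leaves vary continuously in the $C^\infty$ topology. Along the leaves, $\varphi_{-1}$ contracts by a factor $e^{-a}$ or less, $\varphi_1$ expands by at most $e^b$, and the maps $\varphi_t$ with $|t|\leq1$ have uniformly bounded derivatives of each order. We take the same $a,b$ for both metrics.

\begin{prop}\label{smooth}
The map $\Psi$ is smooth.
\end{prop}
\begin{proof}
Denote by $h$ the restriction of $\Psi$ to unstable leaves, and by $D^jh$ its covariant derivatives along them, where they exist. Fix $N\geq2$ with $e^{b-Na}\leq1/4$, and set
\[A(z)=\max_{1\leq j\leq N}|D^jh(z)|^{1/j}.\]
Choose $r>0$ small enough that $\til U_0=\{x;\ d_g(x,\til\Sigma)>r\}$ is non-empty. Take $z_0$ over $\til U_0$, and let $B_k$ be the closed unstable disc of radius $r$ centered at $\varphi_k(z_0)$. Then $\varphi_{-1}(B_k)$ lies in the disc of radius $e^{-a}r$ concentric with $B_{k-1}$. On $B_0$ the map $h$ is an isometry, so $A=1$ there. By induction, $h$ is smooth on each $B_k$. For a given $m$, the number
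\[\Lambda=\max\{A(z);\ z\in B_0\cup\dots\cup B_m\}\]
is therefore finite. We claim that it is bounded independently of $z_0$ and $m$.

Suppose that $\Lambda$ is large. It is attained at some $z\in B_k$ with $k\geq1$; put $z'=\varphi_{-1}(z)$. In normal coordinates of the leaves at $z'$ and $h(z')$, consider the map $x\mapsto h(x/\Lambda)$ on a ball of small fixed radius. Its $C^N$ norm is bounded by a uniform constant, by the definition of $\Lambda$. Its supremum tends to $0$ as $\Lambda\to\infty$, by uniform continuity. Interpolation gives
\[|D^jh(z')|\leq\theta\Lambda^j\quad\textrm{for }1\leq j\leq N-1,\]
where $\theta\to0$ uniformly as $\Lambda\to\infty$. Now differentiate $h=\varphi'_1\circ h\circ\varphi_{-1}$. The term containing $D^Nh(z')$ has norm at most $e^{b-Na}\Lambda^N$. Every other term in $D^jh(z)$, $j\leq N$, is a bounded multiple of a non-empty product of derivatives $D^ih(z')$ with $i<N$, whose orders add up to at most $j$. Hence
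\[|D^jh(z)|\leq C\theta\Lambda^j\ \ (j<N),\qquad |D^Nh(z)|\leq(\tfrac14+C\theta)\Lambda^N.\]
If $C\theta\leq1/4$, this contradicts $A(z)=\Lambda$. The claim follows.

Flowing for a time at most $1$, we obtain uniform $C^N$ bounds for $h$ on a disc of fixed radius around each point $\varphi_t(z_0)$, $t\geq0$. These points are dense in $S\til M$. Indeed, the rays issuing from a point in an open set of directions fill a cone that contains arbitrarily large balls, and $\til U_0$ is cobounded. Since $N$ can be taken arbitrarily large, the Arzel\`a--Ascoli theorem shows that $\Psi$ is uniformly smooth along all strong unstable leaves.

The same argument applies to strong stable leaves. As $\Psi$ commutes with the flows, it is also uniformly smooth along weak unstable leaves. Journ\'e's lemma \cite{Jo} states that a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth. This concludes the proof.
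\end{proof}

\section{Analyticity in the fibers}

In this section, $\Sigma\subset M$ is a compact set on which the sectional curvature is at most $-\kappa<0$. We fix a compact domain $M_0$ with smooth, possibly empty, boundary that contains $\Sigma$ in its interior. Norms without subscript are $L^2(SM_0)$ norms.

\subsection{An estimate in vertical frequency}
The next lemma is essentially due to Paternain--Salo \cite{PaSa}. We give the proof for the weights that we need.

\begin{lemm}\label{PS}
Let $u\in C^\infty(SM_0)$ have degree at most $1$ over $M_0\setminus\Sigma$. For every integer $s\geq n$,
\[\|\Delta^{s/2}u\|\leq\Big(\frac{6}{\kappa s}\Big)^{1/2}\|\Delta^{s/2}Xu\|+(2s)^s\|u\|.\]
\end{lemm}
\begin{proof}
For $k\geq2$, the function $u_k$ is supported over $\Sigma$. The Pestov identity in degree $k$ \cite[Section 3]{PSU} reads
\[(2k+n-1)\|X_+u_k\|^2-(2k+n-3)\|X_-u_k\|^2=\|\nabla^hu_k\|^2-\cjg \mc R\nabla^vu_k,\nabla^vu_k\cjd.\]
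Here $\nabla^v$ is the vertical gradient, $\nabla^h$ the horizontal gradient orthogonal to $v$, and $\mc R$ the Jacobi curvature operator. The right side is at least $\kappa\la_k\|u_k\|^2$. Multiply by $\la_k^{s-1}$, sum over $k\geq s$, and discard the two negative terms containing $X_-u_s$ and $X_-u_{s+1}$. This gives
\[\kappa\sum_{k\geq s}\la_k^s\|u_k\|^2\leq\sum_{k\geq s}\big(c_k\|X_+u_k\|^2-d_k\|X_-u_{k+2}\|^2\big),\]
with $c_k=(2k+n-1)\la_k^{s-1}$ and $d_k=(2k+n+1)\la_{k+2}^{s-1}$. For $k\geq s\geq n$,
\[\frac{c_k}{d_k}\leq\Big(1-\frac2{k+n}\Big)^{2s-2}\leq e^{-s/k}\leq1-\frac s{2k}.\]
Since $X_+u_k=(Xu)_{k+1}-X_-u_{k+2}$, the term of index $k$ on the right is at most
\[\frac{c_k}{1-c_k/d_k}\|(Xu)_{k+1}\|^2\leq\frac6s\la_{k+1}^s\|(Xu)_{k+1}\|^2.\]
For the remaining degrees $k<s$ we use $\la_k\leq(2s)^2$.
\end{proof}

\subsection{Nonlinear transport equations}

\begin{prop}\label{analytic}
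Let $Y\in C^\infty(SM_0,\rr^d)$ have degree at most $1$ over $M_0\setminus\Sigma$. Assume that $XY=F(Y)$, where $F$ is real analytic near $Y(SM_0)$. Then $Y$ is analytic in the fibers over $M_0$.
\end{prop}
\begin{proof}
We first choose suitable norms. Let $\mc D$ be the Lie algebra of $O(n)$-invariant vector fields on $FM_0$. It spans $TFM_0$, contains the horizontal lifts of vector fields on $M_0$, and is a finitely generated module over $C^\infty(M_0)$. Fix generators $D_1,\dots,D_m$. They commute with the $V_\alpha$, act on functions on $SM_0$, and preserve the degree.

On $SM_0$ we can write $X=\sum a_iD_i$, with coefficients $a_i$ that are smooth in $x$ and linear in $v$. As $\mc D$ is a Lie algebra, for each word $D^\beta$ in the generators we get
\begin{equation}\label{comm}
[X,D^\beta]=\sum_{|\beta'|\leq|\beta|}a_{\beta\beta'}D^{\beta'},
\end{equation}
where the $a_{\beta\beta'}$ are again linear in $v$.

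Fix an integer $l>\frac12\dim FM+1$. The formula $\|f\|_{H^l}^2=\sum_{|\beta|\leq l}\|D^\beta f\|_{L^2}^2$ defines the Sobolev norm on $FM_0$, and $H^l$ is an algebra contained in $C^1$. For a function $u$ on $SM_0$, pulled back to $FM_0$, and an integer $s\geq0$, set
\begin{equation}\label{norms}
\|u\|_s^2=\sum_{|\beta|\leq l}\|\Delta^{s/2}D^\beta u\|^2=\sum_{|I|=s}\|V_Iu\|_{H^l}^2.
\end{equation}
The last sum runs over all words of length $s$ in the $V_\alpha$. The equality holds, with the natural normalization of the measures, because $-\sum V_\alpha^2$ commutes with each $V_\alpha$ and acts as $\Delta$ on functions on $SM_0$. Below, constants do not depend on $s$.

Let $a$ be linear in $v$. Multiplication by $a$ changes the degree by $\pm1$, and $(\la_{k+1}/\la_k)^{s/2}\leq e$ for $k\geq s$. Treating $u_{\geq s}$ and $u_{<s}$ separately, we get for $s\geq n$
\[\|\Delta^{s/2}(au)\|\leq C\|\Delta^{s/2}u\|+C(2s)^s\|u\|.\]
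Apply Lemma \ref{PS} to the components of $D^\beta Y$, $|\beta|\leq l$, and use \eqref{comm}. We obtain
\begin{equation}\label{rec1}
\|Y\|_s\leq Cs^{-1/2}\big(\|F(Y)\|_s+\|Y\|_s\big)+C(2s)^s,\qquad s\geq n.
\end{equation}

For a word $I$ of length $s\geq1$, the chain rule writes $V_IF(Y)$ as the sum of the terms $F^{(j)}(Y)(V_{I_1}Y,\dots,V_{I_j}Y)$ over all partitions of $I$ into non-empty subwords $I_1,\dots,I_j$. By analyticity, $\|F^{(j)}(Y)\|_{H^l}\leq C^{j+1}j!$. Put $b_s=\|Y\|_s/s!$. The algebra property and the second expression in \eqref{norms} give
\begin{equation}\label{rec2}
\frac{\|F(Y)\|_s}{s!}\leq\sum_{j\geq1}C^{j+1}\sum_{\substack{s_1+\dots+s_j=s\\ s_i\geq1}}b_{s_1}\cdots b_{s_j}.
\end{equation}
All the $b_s$ are finite, since $Y$ is smooth. For large $s$, the factor $s^{-1/2}$ in \eqref{rec1} allows us to absorb both $\|Y\|_s$ and the term $j=1$ of \eqref{rec2}. Hence there is $C_1\geq1$ such that, for all $s\geq1$,
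\[b_s\leq C_1^s+\sum_{j\geq2}C_1^j\sum_{\substack{s_1+\dots+s_j=s\\ s_i\geq1}}b_{s_1}\cdots b_{s_j}.\]
Let $\delta=1/(4C_1^2)$, and choose $t\in(0,1/C_1)$ with $C_1t/(1-C_1t)\leq\delta/2$. Let $\sigma_S=\sum_{s=1}^Sb_st^s$. If $\sigma_{S-1}\leq\delta$, then
\[\sigma_S\leq\frac\delta2+\sum_{j\geq2}(C_1\delta)^j\leq\delta.\]
By induction, $\|Y\|_s\leq\delta\,s!\,t^{-s}$ for all $s\geq1$. Since $k^s\|Y_k\|_{H^l}\leq\|Y\|_s$, summing over $s$ yields $e^{tk/2}\|Y_k\|_{H^l}\leq C$. The embedding $H^l\subset C^1$ gives \eqref{defan}.
\end{proof}

\section{Unique continuation}

This section proves Theorem \ref{Th5}. We decrease $R$ so that the expansion of $w$ converges in $C^1(\bbar{Z_R})$. Fix a smooth function $\psi$ of $|{\rm Im}\,v|^2$, with values in $[0,1]$, equal to $0$ on $Q_{R/4}$ and to $1$ outside $Q_{R/2}$. We set $Q'=Q_{R/8}$ and $Z'=Z_{R/8}$.

\subsection{An estimate in the complex fibers}
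The vector $\bar v$ is antiholomorphic, so the single function $\bar v\cdot G$ controls all the components of a holomorphic vector $G$.

\begin{lemm}\label{bian}
There is $C>0$ such that, for every holomorphic $G:Q_R\to\cc^n$ and every $\mu\geq1$, the function $f=\sum_j\bar v_jG_j$ satisfies
\begin{equation}\label{bian1}
\int_{Q_{R/2}}|G|^2e^{-2\mu\psi}\leq C\mu\int_{Q_R}|f|^2e^{-2\mu\psi},\qquad \int_{Q'}|G|^2\leq C\int_{Q_{R/4}}|f|^2.
\end{equation}
\end{lemm}
\begin{proof}
Since $v$ is transverse to $Q$ at $v$, the projection $Q\to\cc\mathbb P^{n-1}$ is a local biholomorphism. We may therefore cover $\bbar{Q_{R/2}}$ by finitely many charts in which, after permuting indices, $|v_n|$ is bounded below and $t_j=v_j/v_n$, $j<n$, are coordinates. In such a chart,
\[f/\bar v_n=G_n+\sum_{j<n}\bar t_jG_j.\]

Consider a function $f_0=a(t)+\sum\bar t_jb_j(t)$ on the ball $|t|<h$, with $a$ and the $b_j$ holomorphic. The mean of $t_jf_0$ over the ball equals $c_nh^2b_j(0)$, with $c_n>0$. Let $\chi$ be a bounded radial function on the unit ball, with mean $1$ and $\int|t|^2\chi=0$. The mean of $\chi(t/h)f_0$ equals $a(0)$. Apply these two formulas on a ball $B$ of small radius $h$ centered at a point $t_0$ of the chart. We get
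\begin{equation}\label{mean}
|G(t_0)|^2\leq\frac{C}{h^2{\rm Vol}(B)}\int_B|f|^2.
\end{equation}
Taking $h$ small and fixed, and integrating in $t_0$, gives the second inequality.

For the first, take $h=c\mu^{-1/2}$ with $c>0$ small. Let $\ell$ be a holomorphic affine function whose real part is the first order Taylor polynomial of $\psi$ at $t_0$. Then $\mu|\psi-{\rm Re}\,\ell|$ is uniformly bounded on $B$. Apply \eqref{mean} to $e^{-\mu\ell}G$ and integrate in $t_0$.
\end{proof}

\subsection{The Carleman estimate}
We replace $\Sigma$ by the projection of the support of $w$, and assume that it is non-empty. There is a real function $\Phi\in C^\infty(M)$ without critical points on $\Sigma$. If $M$ is closed, take a Morse function and move its critical points into $M\setminus\Sigma$ by a diffeomorphism. If $M$ is not compact, it carries a function without critical points. Let $\Phi_*=\max_\Sigma\Phi$. For $\eps\in(0,1]$ and $\tau\geq1$, we set
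\[P=e^{\tau\Phi}Xe^{-\tau\Phi}=X-\tau X\Phi,\qquad \|W\|^2=\int_{Z_R}|W|^2e^{-2\eps\tau\psi}.\]
The norm $\|\cdot\|_{Z'}$ is the $L^2$ norm on $Z'$, where the weight equals $1$.

\begin{prop}\label{carleman}
There are $\eps,C>0$ with the following property. Let $u$ be a component of $w$, and $W=e^{\tau\Phi}u$. For $\tau$ large,
\[\tau\|W\|^2+\|\nabla W\|_{Z'}^2+\tau^2\|W\|_{Z'}^2\leq C\|PW\|^2+C_w\tau^2e^{2\tau(\Phi_*-\eps)},\]
where $C_w$ does not depend on $\tau$.
\end{prop}
\begin{proof}
Denote by $\mc E$ any quantity bounded by $C_w\tau^2e^{2\tau(\Phi_*-\eps)}$. The weighted integrals of $|W|^2$, $|dW|^2$ and $\tau^2|W|^2$ over $Z_R\setminus Z_{R/2}$ are of this type. Until $\eps$ is fixed, the constants $c,C$ do not depend on $\eps$, and $\tau\geq1/\eps$ is large.

By Section \ref{sec:fibers}, the formal adjoint of $P$ for the weighted measure is $P^*=-\bbar X-\tau\bbar X\Phi$, and
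\[[P^*,P]=[X,\bbar X]+2\tau\,{\rm Hess}\,\Phi(v,\bar v).\]
We have $\|PW\|^2-\|P^*W\|^2=\cjg[P^*,P]W,W\cjd$. This identity holds for the finite sums $W_{\leq K}$ and passes to the limit in $C^1$. The field $[X,\bbar X]$ is tangent to the fibers, on which $W$ is holomorphic. The weight varies by a bounded factor on balls of radius $1/\tau$ in the fibers. Cauchy's estimates on these balls give $\|[X,\bbar X]W\|^2\leq C\tau^2\|W\|^2+\mc E$. Hence
\begin{equation}\label{adj}
\|P^*W\|^2\leq\|PW\|^2+C\tau\|W\|^2+\mc E.
\end{equation}

Now $P^*W=-\sum_j\bar v_jG_j$, where $G=\nabla W+\tau W\,d\Phi$ is holomorphic in $v$. A horizontal integration by parts gives
\[\|G\|^2=\|\nabla W\|^2+\int_{Z_R}\big(\tau^2|d\Phi|^2-\tau\,{\rm tr}\,{\rm Hess}\,\Phi\big)|W|^2e^{-2\eps\tau\psi}.\]
The same formula holds on $Z'$. As $d\Phi\neq0$ on $\Sigma$, for large $\tau$ we obtain
\begin{equation}\label{lowerG}
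\|G\|^2\geq c\tau^2\|W\|^2,\qquad \|G\|_{Z'}^2\geq\|\nabla W\|_{Z'}^2+c\tau^2\|W\|_{Z'}^2.
\end{equation}
Use the first inequality of \eqref{bian1} in each fiber, with $\mu=\eps\tau$, and then \eqref{adj}:
\[c\tau^2\|W\|^2\leq C\eps\tau\|P^*W\|^2+\mc E\leq C\eps\tau\big(\|PW\|^2+\tau\|W\|^2\big)+\tau\mc E.\]
We fix $\eps$ with $C\eps\leq c/2$. Then $\tau\|W\|^2\leq C\|PW\|^2+\mc E$, and by \eqref{adj} the same bound holds for $\|P^*W\|^2$. The second inequalities of \eqref{bian1} and \eqref{lowerG} give the two remaining terms.
\end{proof}

\subsection{The terms of low degree}
It remains to control the unknown polynomials $p^j$. This is where we use $n\geq3$.

\begin{lemm}\label{division}
Let $n\geq3$ and $\zeta\in\cc^n\setminus\{0\}$. Let $u$ be holomorphic near $S^{n-1}$ in $Q$. If $(\zeta\cdot v)u$ is a polynomial of degree at most $m$, then $u$ is a polynomial of degree at most $m-1$.
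\end{lemm}
\begin{proof}
Let $f=(\zeta\cdot v)u$ and $H=\{v\in Q;\ \zeta\cdot v=0\}$. At a point $v\in H$, the vector $\zeta$ is not proportional to $v$. So $H$ is smooth and $\zeta\cdot v$ vanishes simply on it.

Every connected component of $H$ contains a real point. Indeed, let $E\subset\rr^n$ be the orthogonal complement of ${\rm Re}\,\zeta$ and ${\rm Im}\,\zeta$. It is non-zero, and its unit vectors lie in $H$. If $\zeta\cdot\zeta\neq0$, then $H$ is a non-degenerate affine quadric in a space of dimension $n-1\geq2$, so it is connected. If $\zeta\cdot\zeta=0$, then
\[H=\{v'+t\zeta;\ t\in\cc,\ v'\in E\otimes\cc,\ v'\cdot v'=1\}.\]
This set is connected for $n\geq4$. For $n=3$ it consists of two lines, through the two unit vectors of $E$.

The polynomial $f$ vanishes on $H$ near the real points, hence on all of $H$. Thus $f/(\zeta\cdot v)$ has no poles on the smooth affine variety $Q$, and $u$ is a polynomial. Represent $u\neq0$ by a polynomial of least degree $d$. Its leading part is not divisible by $v\cdot v$. Since $v\cdot v$ is irreducible for $n\geq3$, neither is the leading part of $(\zeta\cdot v)u$. Therefore $d+1\leq m$.
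\end{proof}

Let $\mc H$ be the Hilbert space of holomorphic $L^2$ functions on $Q'$. The spaces of spherical harmonics are inequivalent irreducible representations of $O(n)$, so each map $u\mapsto u_k$ is an orthogonal projection in $\mc H$. We write $|\cdot|_S$ for the norm of $L^2(S^{n-1})$.

\begin{lemm}\label{symbol}
For each $m\geq0$ and $\eta>0$ there are $K>m$ and $C>0$ such that
\[\big|((\zeta\cdot v)u)_{\leq m}\big|_S\leq\eta|\zeta|\,\|u\|_{\mc H}+C\sum_{m<k\leq K}\big|((\zeta\cdot v)u)_k\big|_S\]
for all $\zeta\in\cc^n$ and all $u\in\mc H$ with $u_{<m}=0$.
\end{lemm}
\begin{proof}
Otherwise, for each $i>m$ the inequality with $K=C=i$ fails for some $\zeta_i,u^{(i)}$. Normalize so that $|\zeta_i|=1$ and the left side equals $1$. Then $\|u^{(i)}\|_{\mc H}\leq1/\eta$. Along a subsequence, $\zeta_i\to\zeta$ and $u^{(i)}$ converges weakly to some $u$. In the limit $u_{<m}=0$, and $(\zeta\cdot v)u$ is a non-zero polynomial of degree at most $m$. This contradicts Lemma \ref{division}.
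\end{proof}

\begin{lemm}\label{low}
For each $m\geq0$ and $\eta>0$ there is $C_\eta$ such that
\[\|(PW)_{\leq m}\|_{L^2(SM)}\leq\eta\big(\|\nabla W\|_{Z'}+\tau\|W\|_{Z'}\big)+C_\eta\big(\|(PW)_{>m}\|_{L^2(SM)}+\|W\|_{Z'}\big)\]
for all $\tau\geq1$ and all $W\in C^1(\bbar{Z_R})$ that are holomorphic in $v$, supported over $\Sigma$, and satisfy $W_{<m}=0$.
\end{lemm}
\begin{proof}
Take $K,C$ from Lemma \ref{symbol}, for a number $\eta'$ to be chosen. We prove the inequality with $(PW)_{>m}$ replaced by its part of degree at most $K$. The function $(PW)_{\leq K}$ depends only on $W_{\leq K+1}$, and this truncation decreases the norms on $Z'$. So we may assume that $W$ has degree at most $K+1$. It is then a section of a vector bundle of finite rank.

Suppose first that $W$ is supported over a ball of radius $\delta$ centered at $x_0$. Use normal coordinates and a radially parallel frame. Set $\theta=d\Phi(x_0)$ and $P_0=v\cdot(\pl_x-\tau\theta)$. Take the Fourier transform in $x$, and apply Lemma \ref{symbol} with $\zeta=i\xi-\tau\theta$. Plancherel's theorem gives
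\[\|(P_0W)_{\leq m}\|_{L^2}\leq C_0\eta'\big(\|\nabla W\|_{Z'}+\tau\|W\|_{Z'}\big)+C_K\Big(\sum_{m<k\leq K}\|(P_0W)_k\|_{L^2}+\|W\|_{Z'}\Big),\]
where $C_0$ depends only on $\Phi$ and the metric, and $C_K$ may depend on $K$ and $C$. Moreover,
\[\|(P-P_0)W\|_{L^2}\leq C_K\delta\big(\|\nabla W\|_{Z'}+\tau\|W\|_{Z'}\big)+C_K\|W\|_{Z'}.\]
Choose $\eta'$ small, and then $\delta$ small. This proves the inequality for such $W$.

In general, take cutoffs $\chi_i$ supported in such balls, with $\sum\chi_i^2=1$ near $\Sigma$, and sum the squares of the inequalities for $\chi_iW$. The commutators $[P,\chi_i]$ and $[\nabla,\chi_i]$ are bounded uniformly in $\tau$, so they only contribute to the last term.
\end{proof}

\subsection{Proof of Theorem \ref{Th5}}
Let $W=e^{\tau\Phi}w$, and write
\[PW^j=e^{\tau\Phi}p^j+E^j,\qquad |E^j|\leq C|W|\ \textrm{ on }Z_R.\]
Since $W$ is holomorphic in $v$, we have $\|E^j\|_{L^2(SM)}\leq C\|W\|_{L^2(SM)}\leq C\|W\|_{Z'}$. On $SM$,
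\[e^{\tau\Phi}p^j=(PW^j)_{\leq m_j}-E^j_{\leq m_j},\qquad (PW^j)_{>m_j}=E^j_{>m_j}.\]
All norms on polynomials of degree at most $m_j$ are equivalent, and the weight $e^{-2\eps\tau\psi}$ is at most $1$. Hence $\|e^{\tau\Phi}p^j\|\leq C\|e^{\tau\Phi}p^j\|_{L^2(SM)}$, and Lemma \ref{low} gives
\[\|PW^j\|\leq C\eta\big(\|\nabla W\|_{Z'}+\tau\|W\|_{Z'}\big)+C_\eta\|W\|,\]
with $C$ independent of $\eta$ and $\tau$. Insert this in Proposition \ref{carleman} and sum over $j$. Taking $\eta$ small and then $\tau$ large, we absorb the terms $\|PW^j\|^2$ and obtain
\[\int_{Z'}e^{2\tau\Phi}|w|^2\leq C_we^{2\tau(\Phi_*-\eps)}.\]
Letting $\tau\to\infty$ shows that $w=0$ over the open set $\{\Phi>\Phi_*-\eps\}$. This is impossible, since $\Phi$ attains the value $\Phi_*$ on the projection of the support of $w$. So this support is empty. \qed

\section{Determination of the metric}

\subsection{Proof of Theorem \ref{Th4}}
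Choose a compact neighborhood $M_0$ of $\Sigma$ with smooth boundary, small enough that $y(SM_0)$ lies in an open set $N_0$ where the metric is analytic. By \cite{Gr} there is a proper analytic embedding $e:N_0\to\rr^d$. We identify $N_0$ with its image. Its geodesics solve $\ddot y=B(y)(\dot y,\dot y)$, where $B$ is the Hessian of $e$. An analytic retraction of a tubular neighborhood onto $N_0$ extends $B$ to an analytic function near $N_0$, with values in the bilinear maps $\rr^d\x\rr^d\to\rr^d$. Thus, on $SM_0$,
\begin{equation}\label{geod}
X^2y=B(y)(Xy,Xy).
\end{equation}
The function $Y=(y,Xy)$ has degree at most $1$ over $M_0\setminus\Sigma$, and solves $XY=F(Y)$ with $F(y,\dot y)=(\dot y,B(y)(\dot y,\dot y))$. By Proposition \ref{analytic}, $Y$ is analytic in the fibers.

For $R$ small, the values of $y$ on $\bbar{Z_R}$ over $M_0$ lie in a compact subset of $\cc^d$ near which $B$ is holomorphic. Equation \eqref{geod} then holds on $Z_R$, by analytic continuation in each fiber. Let $\til B$ be a smooth compactly supported function on $\cc^d$ that equals $B$ near this compact set. Let $y_0$ be the fiber average of $y$ in $\rr^d$, and put
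\[q=(Xy)_{\leq1},\qquad w^1=y-y_0,\qquad w^2=Xy-q.\]
The functions $w^1,w^2$ are supported over $\Sigma$, and $w^j_k=0$ for $k<j$. They satisfy
\[Xw^1=p^1+w^2,\qquad Xw^2=p^2+E,\]
where
\[\begin{gathered}
p^1=q-Xy_0,\qquad p^2=\til B(y_0)(q,q)-Xq,\\
E=\til B(y_0+w^1)(q+w^2,q+w^2)-\til B(y_0)(q,q).
\end{gathered}\]
The function $p^j$ has degree at most $j$. Since $\til B$ is Lipschitz and $q,w^2$ are bounded, $|E|\leq C(|w^1|+|w^2|)$ on $Z_R$. All these terms in the equations vanish over $M_0\setminus\Sigma$, so we may extend them by zero to $M$. Theorem \ref{Th5}, applied to the components of $(w^1,w^2)$, gives $w^1=0$. \qed

\subsection{Proof of Theorems \ref{Th3} and \ref{Th2}}
By Lemma \ref{conj} and Proposition \ref{smooth}, $\Psi$ descends to a smooth bijection $SM\to SM'$. It maps the vectors over $U$ onto the vectors over $U'$, hence those over $\Sigma=M\setminus U$ onto those over $M'\setminus U'$. The map $y=\pi'\circ\Psi$ sends orbits to geodesics and is constant on the fibers over $U$. Theorem \ref{Th4} shows that $\pi'\circ\Psi=\phi\circ\pi$ for some smooth map $\phi:M\to M'$.

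Differentiating this identity along the flow gives $d\phi_x(v)=\Psi(x,v)$ for all $(x,v)\in SM$. So $\phi$ is a local isometry, and $\Psi$ maps $S_xM$ onto $S_{\phi(x)}M'$. As $\Psi$ is bijective, so is $\phi$. The lift of $\phi$ determined by $\Psi$ is equivariant and equals $\iota$ on $\til U$. This proves Theorem \ref{Th3}.

Theorem \ref{Th2} is the case $M'=M$, $U'=U$, $\iota={\rm Id}$. The lift of $\phi$ then commutes with $\Gamma$, so the geodesic homotopy from the identity to this lift descends to $M$. \qed

\subsection{Proof of Theorem \ref{Th1}}
We first recall a standard warped product extension.

\begin{lemm}\label{ext}
Let $(M,g)$ be compact and connected, with negative curvature and strictly convex boundary. Write $g=dr^2+h_r$ in a collar $\{-\eps\leq r\leq0\}$ of $\pl M=\{r=0\}$. Then $g$ extends to an admissible metric on $\widehat M=M\cup([0,\infty)\x\pl M)$, and the extension can be chosen to depend only on the metric in the collar.
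\end{lemm}
\begin{proof}
Extend $h_r$ smoothly to $r\geq0$, so that it is constant for $r\geq1$. Let $A=\frac12h_r^{-1}\pl_rh_r$. For small $r$, the metric $g_1=dr^2+h_r$ has negative curvature and $A>0$. Let $f(r)$ be smooth and convex, with $f=0$ for $r\leq0$ and $f'=L$ for $r\geq\delta$. Set $\hat g=dr^2+e^{2f}h_r$.

The level sets of $r$ have shape operator $A+f'$. By the Riccati, Gauss and Codazzi equations, the components of the curvature of $\hat g$ are as follows. The radial part is $-(A'+A^2+2f'A+f'^2+f'')$. The curvature of a tangential plane is $e^{-2f}K_{h_r}$ minus the determinant of the form $A+f'$ on that plane. The mixed part is $e^{-f}$ times that of $g_1$.

For $r\geq\delta$, the sectional curvature of $\hat g$ is therefore at most $-L^2+C(L+1)$. For $0\leq r\leq\delta$ with $\delta$ small, it is at most the maximal curvature of $g_1$ there plus $CL\delta$. The constant $C$ does not depend on $L$ or $\delta$. Choose $L$ large and then $\delta$ small. For $r\geq1$, $\hat g$ is a warped product with exponential warping function, so its curvature and the covariant derivatives of its curvature are bounded.
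\end{proof}

Let $g,g'$ be as in Theorem \ref{Th1}. Their boundary distance functions agree near the diagonal of $\pl M\x\pl M$. By \cite[Theorem 1.1]{SUV}, for $n\geq3$ this implies that, near each strictly convex boundary point, the metrics are isometric by a map fixing the boundary. Such a map preserves boundary normal coordinates. Hence, in their respective normal coordinates, $g$ and $g'$ have the same expression $dr^2+h_r$ for $-\eps\leq r\leq0$. We take $\eps$ small enough that the level sets of $r$ in this collar are strictly convex.

Attach the same ends to both metrics by Lemma \ref{ext}. In both extensions, take for $U$, respectively $U'$, the set $\{r>-\eps\}$. The identity in the coordinates lifts to an equivariant Riemannian isometry $\iota:\til U\to\til U'$ that fixes $\pl\til M$ pointwise. The metric $g'$ is analytic near the complement of $U'$, which is a compact subset of the interior of $M$.

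It remains to check that $\iota$ preserves distances. Let $p,q\in\til U$, and let $\gamma$ be the complete unit speed $g$-geodesic through them. If the segment $[p,q]$ lies in $\til U$, then $d_{g'}(\iota p,\iota q)\leq d_g(p,q)$.

Otherwise, the segment meets the complement of $\til U$. This complement is connected and locally convex, hence convex, and the same is true of $\til M$. So $\gamma^{-1}(\til U)$ consists of two half-lines, one containing $p$ and the other $q$. In the collar,
\[(r\circ\gamma)''\geq c\big(1-((r\circ\gamma)')^2\big)\]
for some $c>0$, so each half-line crosses $\pl\til M$. Call the crossing points $x_-$ and $x_+$. Let $\gamma'$ be the complete $g'$-geodesic through $x_-$ and $x_+$. By assumption it has the same length as $\gamma$ between these points. Differentiating $d_g=d_{g'}$ along the boundary shows that its velocities at $x_\pm$ are the images of those of $\gamma$ by $d\iota$. With a common parametrization, we thus have $\gamma'=\iota\circ\gamma$ on both half-lines, and $d_{g'}(\iota p,\iota q)=d_g(p,q)$.

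In all cases $\iota$ does not increase distances. Exchanging the two metrics shows that it preserves them. Theorem \ref{Th3} now gives an isometry between the extensions which agrees with $\iota$ on $U$. It maps $M$ onto $M$ and fixes $\pl M$ pointwise. \qed

\begin{thebibliography}{RoZu}

\bibitem[BGJ]{BGJ} Y. Guedes Bonthonneau, C. Guillarmou, M. J\'ez\'equel, \emph{Scattering rigidity for analytic metrics}, arXiv:2201.02100.

\bibitem[BoPa]{BoPa} J. Bohr, G. P. Paternain, \emph{The transport Oka--Grauert principle for simple surfaces}, J. \'Ec. polytech. Math. 10 (2023).

\bibitem[BuKa]{BuKa} K. Burns, A. Katok, \emph{Manifolds with non-positive curvature}, Ergodic Theory Dynam. Systems 5 (1985).

\bibitem[CGL]{CGL} M. Ceki\'c, C. Guillarmou, T. Lefeuvre, \emph{Local lens rigidity for manifolds of Anosov type}, arXiv:2204.02476.

\bibitem[Cr]{Cr} C. Croke, \emph{Rigidity for surfaces of non-positive curvature}, Comment. Math. Helv. 65 (1990).

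\bibitem[DeKa]{DeKa} D. DeTurck, J. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ec. Norm. Sup\'er. 14 (1981).

\bibitem[ErLe]{ErLe} A. Erchenko, T. Lefeuvre, \emph{Marked boundary rigidity for surfaces of Anosov type}, arXiv:2305.06893.

\bibitem[Gr]{Gr} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. 68 (1958).

\bibitem[Gu]{Gu} C. Guillarmou, \emph{Lens rigidity for manifolds with hyperbolic trapped set}, J. Amer. Math. Soc. 30 (2017).

\bibitem[GuLe]{GuLe} C. Guillarmou, T. Lefeuvre, \emph{The marked length spectrum of Anosov manifolds}, Ann. of Math. 190 (2019).

\bibitem[GuMa]{GuMa} C. Guillarmou, M. Mazzucchelli, \emph{Marked boundary rigidity for surfaces}, Ergodic Theory Dynam. Systems 38 (2018).

\bibitem[Ha]{Ha} U. Hamenst\"adt, \emph{Cocycles, symplectic structures and intersection}, Geom. Funct. Anal. 9 (1999).

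\bibitem[HeIH]{HeIH} E. Heintze, H.-C. Im Hof, \emph{Geometry of horospheres}, J. Differential Geom. 12 (1977).

\bibitem[Jo]{Jo} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem[KaHa]{KaHa} A. Katok, B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem[Le]{Le} T. Lefeuvre, \emph{Local marked boundary rigidity under hyperbolic trapping assumptions}, J. Geom. Anal. 30 (2020).

\bibitem[LMM]{LMM} R. de la Llave, J. M. Marco, R. Moriy\'on, \emph{Canonical perturbation theory of Anosov systems and regularity results for the Livsic cohomology equation}, Ann. of Math. 123 (1986).

\bibitem[Ot]{Ot} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990).

\bibitem[PaSa]{PaSa} G. P. Paternain, M. Salo, \emph{Carleman estimates for geodesic X-ray transforms}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

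\bibitem[PPS]{PPS} F. Paulin, M. Pollicott, B. Schapira, \emph{Equilibrium states in negative curvature}, Ast\'erisque 373 (2015).

\bibitem[PSU]{PSU} G. P. Paternain, M. Salo, G. Uhlmann, \emph{Invariant distributions, Beurling transforms and tensor tomography in higher dimensions}, Math. Ann. 363 (2015).

\bibitem[RoZu]{RoZu} L. Robbiano, C. Zuily, \emph{Uniqueness in the Cauchy problem for operators with partially holomorphic coefficients}, Invent. Math. 131 (1998).

\bibitem[St]{St} P. Stefanov, \emph{Local and global lens rigidity and tensor tomography on Riemannian surfaces}, arXiv:2612.40316.

\bibitem[SUV]{SUV} P. Stefanov, G. Uhlmann, A. Vasy, \emph{Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge}, Ann. of Math. 194 (2021).

\bibitem[Ta]{Ta} D. Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations 20 (1995).

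\bibitem[TT]{TT} \emph{Tensor tomography from two local theorems}, preprint, arXiv:2612.35865.

\end{thebibliography}

\end{document}
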